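# A distance formula for triangulations with constants independent of the surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a distance formula of Masur–Minsky type whose constants do not depend on the surface, which may be of infinite type. It has two terms: the logarithm of an intersection number, and the largest total twisting along a family of pairwise crossing curves. It computes the simultaneous flip distance between two triangulations once at most one puncture per triangle has been added. It also computes distance in the thick part of Teichmüller space. On a punctured surface of finite type, the topology enters only through an additive error of order $\log|\chi|$.

## 1. Introduction

The distance formula of Masur and Minsky [MM] is the basic tool for measuring distances in mapping class groups and in their models, such as flip graphs [GL] and the thick part of Teichmüller space. Its constants deteriorate with the topology: Aougab, Taylor and Webb [ATW] bound them exponentially from below and factorially from above. So it gives little information in large genus and none in infinite type. This article shows that for $L^\infty$ metrics there is a formula with universal constants.

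Let $\Sigma$ be an orientable surface obtained by gluing finitely or countably many triangles and removing the vertices. Fossas and Parlier [FP] introduced the graph $\mathcal F(\Sigma)$ of its triangulations, in which an edge is a set of flips performed simultaneously. Write $d$ for its metric, and $K(S,T)$ for the largest number of times an arc of one of $S,T$ crosses the other triangulation. They proved that $d(S,T)$ is finite exactly when $K(S,T)$ is, with a lower bound logarithmic in $K$ and an upper bound exponential in $K$. They also asked how far this graph models the deformation spaces of the smooth theory.

For a curve $\gamma$, let $d_\gamma$ be the annular projection distance, which measures relative twisting about $\gamma$. Fix a threshold $M$. Let $[t]_M$ equal $t$ if $t\ge M$ and $0$ otherwise, and set
$$W_M(x,y)=\sup_\Gamma\sum_{\gamma\in\Gamma}[d_\gamma(x,y)]_M,\qquad D(S,T)=\log\big(1+K(S,T)\big)+W_M(S,T).$$
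Here $\Gamma$ ranges over finite families of **pairwise crossing** curves. This restriction reflects the fact that twists about disjoint curves can be performed at the same time.

A *hexagon* of $S$ and $T$ is the intersection of a triangle of $S$ with a triangle of $T$ whose vertices alternate, as seen in the universal cover. Put a new puncture in every hexagon. Joining each new puncture to the vertices of its triangle of $S$ gives a triangulation $S^*$, and doing the same in $T$ gives $T^*$.

Throughout, $\varepsilon\le\varepsilon_0$ and $M\ge M_0(\varepsilon)$, where $\varepsilon_0$ and the function $M_0$ are universal. The symbols $\lesssim$ and $\asymp$ hide multiplicative constants that **depend only on $\varepsilon$ and $M$**.

**Theorem 1.1.** *Let $\Sigma$ be of finite or infinite type, and let $S,T$ lie in the same component of $\mathcal F(\Sigma)$. Then*
$$d(S^*,T^*)\asymp D(S,T)\lesssim d(S,T).$$
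*In particular, $d(S,T)\asymp D(S,T)$ when there is no hexagon.*

The new punctures cannot be omitted in general (Proposition 4.1). The proof uses a bounded sequence of simultaneous flips that contracts a potential along every arc of $T$, except where the arc runs around a spiral. The main point is that spirals can delay one another only if they cross.

Let $X_S$ be the hyperbolic surface on which $S$ has zero shears. A surface is *$\varepsilon$-thick* if its closed geodesics have length at least $\varepsilon$. Write $d_{\mathcal T}$ for the Teichmüller metric and $d_\varepsilon$ for the path metric it induces on the $\varepsilon$-thick part.

**Theorem 1.2.** *Let $S,T$ be as in Theorem 1.1, and let $\nu\le\infty$ be the supremum of their vertex degrees. Then*
$$d_\varepsilon(X_S,X_T)\lesssim D(S,T)\lesssim d_\varepsilon(X_S,X_T)+\log\nu .$$

If $S$ has bounded degree, the quasiconformal mapping classes of $X_S$ are those that preserve the component of $S$ [SW]. Theorem 1.2 is then a distance formula for this big mapping class group. In finite type we obtain a statement about all thick points.

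**Theorem 1.3.** *Let $X,Y$ be $\varepsilon$-thick points of the Teichmüller space of a finite type surface $\Sigma$. Then $d_{\mathcal T}(X,Y)+W_M(X,Y)\lesssim d_\varepsilon(X,Y)+1$. If $\Sigma$ has a puncture, then*
$$d_\varepsilon(X,Y)\lesssim d_{\mathcal T}(X,Y)+W_M(X,Y)+\log\big(1+|\chi(\Sigma)|\big).$$
*If $\Sigma$ is closed, the same holds with the last term replaced by a constant depending on the genus.*

Additive terms disappear under iteration, which gives the following.

**Corollary 1.4.** *For every mapping class $\varphi$ of every finite type surface, the stable translation lengths in $d_\varepsilon$ and $d_{\mathcal T}$ satisfy*
$$\tau_\varepsilon(\varphi)\asymp\tau_{\mathcal T}(\varphi)+\limsup_{n\to\infty}\tfrac1n W_M(X,\varphi^nX),$$
*where $X$ is any $\varepsilon$-thick point.*

With constants depending on a fixed finite type surface, such estimates follow from [MM] and the formulas of Rafi and Choi–Rafi [Ra, CR]. What is new is the uniformity. Lackenby and Yazdi [LY], extending work of Bell [Bel], connect two triangulations by $O(|\chi|^3)\log i(S,T)$ flips and twist powers. Rafi and Tao [RT] used simultaneous moves to estimate the diameter of thick moduli space. In infinite type, the comparisons with Teichmüller theory in [PS, SW] concern finiteness of distances.

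Several ingredients are borrowed. Splitting all large branches of a train track at once is used by Agol [Ag]. Treating spirals separately goes back to [AHT, EN]. Shortening all long paths at once is the idea of parallel tree contraction [MR], which has counterparts for flips and Whitehead moves in [BC+, RT]. The lower bound is a standard use of Behrstock's inequality [Beh].

**Organization.** Section 2 contains the definitions and the lower bounds. Theorem 1.1 is proved in Section 3. Section 4 proves Theorems 1.2 and 1.3 and shows that the added punctures are needed.

## 2. Setup and preliminary results

Surfaces, arcs, triangulations and flips are as in [FP], except that finite type is allowed. Vertices may have infinite degree. A *curve* is a simple closed curve that is neither trivial nor homotopic to a puncture. Arcs and curves are taken in minimal position, and tildes denote lifts to the universal cover. We use the bound $K(S,T)\le4^{d(S,T)}$ from [FP].

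As a Riemann surface, $X_U$ is obtained by gluing unit equilateral triangles according to $U$ and deleting the vertices. In its hyperbolic metric $U$ lifts to the Farey tessellation, so $X_U$ is $1$-thick. A simultaneous flip is realized by a $3$-quasiconformal map, affine on each flipped rhombus. It therefore moves $X_U$ a Teichmüller distance less than $1$.

We use two standard facts about surfaces at Teichmüller distance $t$. Lengths of closed geodesics differ by a factor of at most $e^{2t}$. The change of marking is represented by an $L$-bi-Lipschitz map with $\log L\le C(1+t)$, for a universal $C$; this follows by applying the Douady–Earle extension [DE] to steps of unit length.

Consider the compactified annular cover of a curve $\gamma$, and the arcs joining its two boundary circles. As in [MM], the distance between two distinct arcs is one plus their number of crossings. A triangulation, or a curve crossing $\gamma$, projects to the set of its lifts that cross the core. A hyperbolic surface projects to the set of geodesics perpendicular to the core. Each projection has diameter at most $1$, and $d_\gamma(x,y)$ is the diameter of the union of the two projections.

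An *object* is a triangulation or an $\varepsilon$-thick surface. Two objects are *neighbours* if they are triangulations related by a flip, or surfaces at Teichmüller distance at most $1$, or a pair $U,X_U$.

**Lemma 2.1.** *There is $B=B(\varepsilon)\ge1$ with the following properties.*

1. *If $\gamma$ and $\delta$ cross and $x$ is an object, then $\min\{d_\gamma(x,\delta),d_\delta(x,\gamma)\}\le B$.*
2. *If $x$ and $y$ are neighbours, then $d_\gamma(x,y)\le B$ for every $\gamma$.*

*Proof.* Part (1) is Behrstock's inequality. We follow the idea of Leininger's proof (see [Man]). Let $\tilde\delta$ cross $\tilde\gamma$, and let $g$ generate the stabilizer of $\tilde\gamma$. Suppose a geodesic $a$ crosses $g^{-1}\tilde\delta$, $\tilde\delta$ and $g\tilde\delta$. Then $a$ and $\tilde\gamma$ both join the half-plane beyond $g^{-1}\tilde\delta$ to the half-plane beyond $g\tilde\delta$. Since $\delta$ is simple, the translates of these half-planes by the stabilizer of $\tilde\delta$ are pairwise disjoint. So $a$ and $\tilde\gamma$ are at distance at most $2$ in the annular cover of $\tilde\delta$.

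If $x$ is a triangulation with $d_\gamma(x,\delta)\ge4$, a lift of one of its arcs serves as $a$. Now let $x$ be a surface with $d_\gamma(x,\delta)>2/\varepsilon+4$. Then some $\tilde\delta$ projects to a segment of $\tilde\gamma$ of length more than $2+2\ell(\gamma)$. Take for $a$ the perpendicular to $\tilde\gamma$ at $\tilde\gamma\cap\tilde\delta$. It crosses $g^{\pm1}\tilde\delta$ and makes an angle at least $\pi/4$ with $\tilde\delta$. Its projection to $\tilde\delta$ therefore has length less than $2$, which bounds $d_\delta(x,\gamma)$.

For (2), arcs of triangulations related by a flip cross at most once. A bi-Lipschitz map sends a perpendicular of $\tilde\gamma$ to a quasi-geodesic with bounded projection to the new axis. Finally, if a Farey edge $a$ crosses $\tilde\gamma$, then $a$ and $ga$ have no common endpoint, so they are a definite distance apart. This bounds the length of the projection of $a$ by $\ell(\gamma)$ plus a constant. ∎

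From now on $M\ge M_0=\max\{100,10B\}$.

**Proposition 2.2.** *If $x_0,\dots,x_n$ are objects and consecutive ones are neighbours, then $W_M(x_0,x_n)\le2Bn$. In particular,*
$$D(S,T)\lesssim d(S,T)\qquad\text{and}\qquad W_M(X,Y)\lesssim d_\varepsilon(X,Y)+1.$$

*Proof.* Say that $\gamma$ is active at $i$ if $d_\gamma(x_0,x_i)$ and $d_\gamma(x_i,x_n)$ both exceed $2B$. Suppose $t=d_\gamma(x_0,x_n)\ge M$. By Lemma 2.1(2), $\gamma$ is active at no fewer than $t/B-5\ge t/(2B)$ indices.

It remains to see that two crossing curves $\gamma,\delta$ with projection distances at least $M$ are never active together. If they are both active at $i$, we may assume $d_\gamma(x_i,\delta)\le B$. Then $d_\gamma(x_0,\delta)$ and $d_\gamma(x_n,\delta)$ exceed $B$. Lemma 2.1(1) now gives $d_\delta(x_0,x_n)\le2B$, a contradiction. ∎

The upper bound will first be obtained in terms of a more rigid kind of twisting. Write $h(c)=i(c,S)$.

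**Definition 2.3.** Let $\gamma$ be a non-trivial simple closed curve, and let $c\neq\gamma$ be an arc or a simple closed curve. We say that $c$ *winds $r$ times around $\gamma$ in $U$* if some lift of $c$ crosses $e,ge,\dots,g^re$. Here $e$ is an arc of $\tilde U$ crossing a lift $\tilde\gamma$, and $g$ generates the stabilizer of $\tilde\gamma$.

Let $R\ge100$. A *tower* for $(S,T)$ consists of distinct non-trivial simple closed curves $\delta_1,\dots,\delta_s$, an arc $\delta_{s+1}$ of $T$, and integers $r_1,\dots,r_s\ge R$, such that $\delta_k$ winds $r_i$ times around $\delta_i$ in $S$ whenever $i<k$. Let $\sigma_R(S,T)$ be the supremum of $\sum r_i$ over all towers.

**Lemma 2.4.** *In a tower, $\delta_1,\dots,\delta_s$ are pairwise crossing curves with $d_{\delta_i}(S,T)\ge r_i$, and $h(\delta_k)\ge(r_i-1)h(\delta_i)$ for $i<k$. In particular, $\sigma_R(S,T)\le W_R(S,T)$.*

*Proof.* Let $\xi,\eta$ be the endpoints of a lift of $\delta_k$ crossing $e,\dots,g^{r_i}e$. Neither is fixed by $g$. Suppose they lie in the same component of the circle minus the fixed points of $g$. Then one of $g^{\pm1}\xi$ lies between them, so the lift crosses its own translate, which is impossible. Hence $g$ is hyperbolic and the lift crosses its axis.

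Taking $k=s+1$ gives $d_{\delta_i}(S,T)\ge r_i$. For the last inequality, recall that in the tree dual to $\tilde S$, the axes of two non-commuting elements overlap in less than the sum of their translation lengths. ∎

## 3. The proof of Theorem 1.1

We first treat pairs with no hexagon. The target $T$ is fixed, as is an integer $R\ge100$.

**Bases and strands.** For an arc $e$ of a triangulation $\tilde U$, let $\mathcal C(e)$ be the set of arcs of $\tilde T$ crossing it. Its cardinality $w(e)$ is the *weight* of $e$.

Consider a triangle of $\tilde U$ that is not a triangle of $\tilde T$. If no arc of $\tilde T$ enters it from a vertex, then each of its corners is cut off by an arc of $\tilde T$, and it contains a hexagon. If an arc does enter it from a vertex, that vertex is unique, because two such arcs would cross. We call this vertex the *apex*, the opposite side the *base*, and the other two sides the *legs*. Every arc of $\tilde T$ meeting the interior then crosses the base. So there is no hexagon in the triangle, and if $a,b$ are the legs and $e$ is the base,
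$$\mathcal C(a)\sqcup\mathcal C(b)\subsetneq\mathcal C(e).\tag{3.1}$$
In particular the base is the unique heaviest side, and every base can be flipped.

Suppose that $U$ and $T$ have no hexagon. A *strand* of $U$ is either of the following:

- an arc of $T$ that is not in $U$;
- a non-trivial simple closed curve that crosses only arcs of positive weight, and crosses the base whenever it passes through a triangle.

Orient a strand. Label each of its passages through a triangle by $+$ if it leaves through the base, and by $-$ if it enters through the base. An arc is *large* if it is the base of both adjacent triangles. A strand crosses a large arc exactly where its word contains $+-$.

**Lemma 3.1.** *Let $U'$ be obtained from $U$ by flipping a base $e$ to $e'$, and let $f$ be the heaviest of the five arcs of $U$ in the quadrilateral.*

1. *$U'$ and $T$ have no hexagon, and $\mathcal C(e')\subset\mathcal C(f)$.*
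2. *Every strand of $U'$ is a strand of $U$, and it crosses $f$ whenever it passes through the quadrilateral.*
3. *If $e$ is large, then $f=e$. In the word of a strand of $U'$, each $+-$ at $e$ is replaced by $-+$ if the strand crosses $e'$, and by a single letter otherwise.*

*Proof.* Suppose $e$ is large, with apexes $p,p'$ on its two sides. If $e'\in T$, the new triangles have a side in $T$ and contain no hexagon. Otherwise, arcs of $T$ issuing from $p$ and $p'$ enter different new triangles, since they are disjoint. Then $e'$ is a leg of both new triangles. A path through the quadrilateral that avoids $e$ crosses $e'$. It therefore either crosses an arc of weight zero or passes from one leg to another in a new triangle. This gives (2) and (3).

Suppose instead that $e=uv$ is the base of a triangle with apex $p$, and a leg of a triangle with apex $v$ and base $f=uz$. Then $e'=pz$. Arcs issuing from the two apexes cross $f$. So $upz$ has apex $p$ and base $f$, while $pvz$ has apex $v$ and base $e'$. A path through the quadrilateral that avoids $f$ passes from leg to leg in one of these triangles, which gives (2).

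In both cases (3.1) gives $\mathcal C(e')\subset\mathcal C(f)$. ∎

Suppose $U$ is obtained from $S$ by flipping bases. Composing the assignments $e'\mapsto f$ gives an equivariant map from the arcs of $\tilde U$ to those of $\tilde S$. A strand crosses the images of the arcs it crosses, in weakly the same order. This has two consequences for strands of $U$.

- **(W1)** If one strand winds $r$ times around another in $U$, it does so in every earlier triangulation.
- **(W2)** If non-overlapping segments of $c$ wind $r_1,r_2,\dots$ times around $\gamma_1,\gamma_2,\dots$ in $U$, then $\sum r_k\,h(\gamma_k)\le h(c)$.

**Sweeps.** The *level* of an arc is $\lfloor\log_2w\rfloor$, and the level of a triangle is that of its base. By (3.1), a triangle of level $j$ has at most two sides of level $j$. Join two triangles of level $j$ whenever they share an arc of level $j$. The components of the resulting graph, called *corridors*, are paths or cycles.

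A *spiral* is a corridor that is a cycle of length at most $4$. Its core is a strand. A *block* is a set of five distinct consecutive triangles of a corridor, none of them an end of the corridor.

**Lemma 3.2.** *By flipping at most four bases inside a block, one can arrange that a path crossing the block from end to end meets only four triangles.*

*Proof.* Let the triangles be $\Delta_1,\dots,\Delta_5$, with $\Delta_i$ lying between arcs $e_{i-1}$ and $e_i$ of level $j$. The third side $f_i$ of $\Delta_i$ has lower level. Label $\Delta_i$ by $+$ if its base is $e_i$, and by $-$ otherwise.

At least three of the $f_i$ lie on the same side of the block. So two of them, $f_i$ and $f_k$ with $i<k$, are consecutive on that side and are not labelled $(-,+)$. After reversing the block if necessary, $\Delta_i$ is labelled $+$.

The arcs $e_i,\dots,e_{k-1}$ issue from the common vertex of $f_i$ and $f_k$. Flip them in this order. If $e_m$ has just been flipped and $m<k-1$, then $e_{m+1}$ is the base of the new triangle containing $f_i$. Indeed, $f_i$ is lighter than $e_{m+1}$, and the proof of Lemma 3.1 shows that the new arc is a leg of that triangle. So every flip is the flip of a base. The last one cuts off a triangle with sides $f_i$ and $f_k$. ∎

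A *sweep* has two phases. First, choose a maximal family of disjoint blocks and apply Lemma 3.2 to all of them. Second, perform $36R^2$ rounds, in each of which all large arcs are flipped. Each triangle has at most one base, so each round is a simultaneous flip. A sweep thus consists of at most $36R^2+4$ simultaneous flips.

A *run* of a strand is a maximal segment following one corridor. A run is *long* if it makes at least $5R$ passages through triangles, or if it is a whole closed strand. Put $A=1800R$ and give a passage through a triangle of level $j$ the *mass* $A^j$. Let $\Phi_U(c)$ be the total mass of $c$, and let $E_U(c)$ be the mass of its long runs in spirals.

**Lemma 3.3.** *If $U'$ is obtained from $U$ by a sweep and $c$ is a strand of $U'$, then*
$$\Phi_{U'}(c)\le0.98\,\Phi_U(c)+E_U(c).$$

*Proof.* Consider a run of level $j$ with $k$ passages. The first phase does not flip the arcs at its ends, and replaces it by passages of level at most $j$. In the second phase, Lemma 3.1(3) lets us match the new passages injectively to old ones of at least the same level. So each passage in $U'$ descends from a run in $U$, and we bound the mass of the descendants of each run.

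*Long runs in spirals.* These are untouched by the first phase, and contribute at most $E_U(c)$.

*Other long runs.* By maximality, any fifteen consecutive passages of the run cross a chosen block from end to end. The two blocks that may be crossed partially add at most eight passages. So the run has at most $k-\lfloor k/15\rfloor+8\le29k/30$ descendants. If the run is a whole closed strand, it crosses at least $k/9$ chosen blocks and the same bound holds.

*Short runs.* A short run has at most $6R$ descendants. If it ends at an arc of level $j$, the adjacent passage has level greater than $j$. We charge the descendants to that passage, at a cost of at most $6R/A$ times its mass.

Otherwise call the run *sealed*: at both ends it crosses an arc of lower level or reaches an endpoint of $c$. After the first phase, its descendants of level $j$ form sealed runs. A sealed run begins with $+$ and ends with $-$, so it contains $+-$. Its end arcs are legs, so they are not flipped in the next round. Hence after that round its descendants of level $j$ again form sealed runs, and each has fewer pairs consisting of a $+$ followed at some later place by a $-$. After $36R^2$ rounds no descendant of level $j$ remains. The descendants then have mass at most $6RA^{j-1}$, which we charge to one passage of the run itself.

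Each passage is charged at most three times. Since $29/30+18R/A<0.98$, the lemma follows. ∎

**Lemma 3.4.** *Let $U'$ be obtained from $U$ by a sweep, and let $\gamma$ be the core of a spiral of $U$. Suppose that $\gamma$ and $c$ are strands of $U'$, and that $c$ winds $r\ge1$ times around $\gamma$ in $U'$. Then it winds $r+1$ times in $U$.*

*Proof.* Fix the two lifts. At any stage of the sweep, let $N$ be the number of arcs that both cross, and let $m\le4$ be the number of arcs crossed by $\gamma$. The winding number of these lifts is $\lfloor(N-1)/m\rfloor$, and it never increases. The first phase changes neither $N$ nor $m$. In the second phase neither increases.

We claim that $N$ decreases within any three rounds. Read the word of $\tilde\gamma$, starting at the triangle where the two lifts come together. The first letter is $+$, since both lifts must cross the base. The cyclic word of $\gamma$ contains a $-$, so the first $-$ occurs in position at most $4$. If it is in position $2$, the first common arc is flipped. The new arc is not common, because the two lifts entered the quadrilateral differently, so $N$ decreases. Otherwise, either $N$ decreases or the first $-$ moves one place to the left. This proves the claim.

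There are twelve consecutive rounds during which $m$ is constant. During these, $N$ decreases by at least $4\ge m$. ∎

**Proposition 3.5.** *If $S$ and $T$ have no hexagon, they are joined by at most*
$$C_R\big(\log(1+K(S,T))+\sigma_R(S,T)\big)$$
*simultaneous flips of bases, where $C_R$ depends only on $R$.*

*Proof.* Assume $S\ne T$ and write $K=K(S,T)$. Let $U_t$ be the result of $t$ sweeps applied to $U_0=S$, with masses $\Phi_t$ and $E_t$. Say that a strand $c$ of $U_{t+1}$ *waits for* $\gamma$ at time $t$ if it has a long run in a spiral of $U_t$ with core $\gamma$. This includes the case $c=\gamma$. Define the *delay* of a strand by $n_0=0$ and
$$n_{t+1}(c)=\max\big(\{n_t(c)\}\cup\{n_t(\gamma)+1: c\text{ waits for }\gamma\text{ at time }t\}\big).$$

*Step 1.* We show that every strand $c$ of $U_t$ satisfies
$$\Phi_t(c)\le 2h(c)\,A^{\log_2K}\,(0.99)^t\,200^{\,n_t(c)}.\tag{3.2}$$
This is clear for $t=0$. Assume it for $t$, and let $c$ be a strand of $U_{t+1}$.

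Suppose $c$ is not itself the core of a spiral. A long run with $k$ passages in a spiral of length $m$ winds $r=\lfloor(k-2)/m\rfloor$ times around the core $\gamma$. We have $r\ge R$ and $r\ge k/(2m)$, so the mass of the run is at most $2r\,\Phi_t(\gamma)$. Apply (3.2) to each such $\gamma$, and sum using (W2):
$$E_t(c)\le2\cdot2h(c)\,A^{\log_2K}\,(0.99)^t\,200^{\,n_{t+1}(c)-1}.$$
If $c$ is the core of a spiral, then $E_t(c)=\Phi_t(c)$ and the same inequality holds. Since $0.98+2/200=0.99$, Lemma 3.3 gives (3.2) for $t+1$.

*Step 2.* We show that $n_t(c)\le\sigma_R(S,T)$ when $c$ is an arc of $T$. Let $n=n_t(c)$. By definition there are times $t_1<\dots<t_n$ and strands $\gamma_1,\dots,\gamma_n,\gamma_{n+1}=c$ such that $\gamma_{i+1}$ waits for $\gamma_i$ at time $t_i$. Merge consecutive equal terms to obtain $\delta_1,\dots,\delta_s,\delta_{s+1}=c$. Say that $\delta_i$ accounts for $b_i$ terms, the last of which occurs at time $u_i$.

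We claim that for $k>i$, the strand $\delta_k$ differs from $\delta_i$ and has a long run in its spiral at time $u_i$. For $k=i+1$ this holds by definition. For larger $k$, the strand $\delta_k$ winds $R$ times around $\delta_{k-1}$ at time $u_{k-1}$. By (W1) it does so at time $u_i$ too. At that time it therefore contains several full periods of $\delta_{k-1}$, and by induction these contain the required run. This proves the claim.

So $\delta_k$ winds $R$ times around $\delta_i$ at time $u_i$. Apply Lemma 3.4 at each of the $b_i-1$ earlier times assigned to $\delta_i$, and use (W1) in between. We find that $\delta_k$ winds $r_i=R+b_i-1$ times around $\delta_i$ in $S$. This is a tower with $\sum r_i\ge\sum b_i=n$.

*Step 3.* An arc $c$ of $T$ that is not in $U_t$ has $\Phi_t(c)\ge1$ and $h(c)\le K$. By Steps 1 and 2, this is impossible once $t$ exceeds a constant, depending only on $R$, times $\log(1+K)+\sigma_R(S,T)$. At that point $U_t=T$. ∎

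**Hexagons.** Now let $S,T$ be arbitrary triangulations in one component, and let $Q$ be the set of new punctures. Draw all arcs of $S^*$ and $T^*$ as geodesics of $X_S$. They are then in minimal position in $\Sigma\setminus Q$. Call the new arcs of $T^*$ *prongs*.

**Lemma 3.6.** *The triangulations $S^*$ and $T^*$ have no hexagon. Moreover,*
$$K(S,T)\le K(S^*,T^*)\le15K(S,T)\qquad\text{and}\qquad\sigma_{R+1}(S^*,T^*)\le2\sigma_R(S,T).$$

*Proof.* The three prongs at $q\in Q$ enter the three triangles of $S^*$ at $q$, so each of these has apex $q$. The other triangles of $S^*$ either have an apex already or belong to $T$. So there is no hexagon. With $K=K(S,T)$, a triangle of $\tilde S$ meets at most $3K$ arcs and $3K+1$ triangles of $\tilde T$, and symmetrically. This gives the bounds on $K$.

Take a tower for $(S^*,T^*)$. Its curves are strands, because an arc of $T^*$ follows each of them for more than a period. In a subdivided triangle of $S$, a closed strand enters through one side, crosses exactly one new arc, and leaves through another side. Hence, viewed in $\Sigma$, each $\delta_i$ crosses $S$ without backtracking. It is non-trivial, and $i(\delta_i,S)\ge\frac12i(\delta_i,S^*)$. By Lemma 2.4 the numbers $i(\delta_i,S)$ strictly increase, so the curves remain distinct in $\Sigma$. Every period contains an arc of $S$, so winding numbers drop by at most one.

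Finally, suppose $\delta_{s+1}$ is a prong. Replace it by a side of its triangle of $T$ with the same ideal endpoint. This side crosses every arc of $\tilde S$ that the prong crosses. We obtain a tower for $(S,T)$ with the integers $r_i-1$. ∎

For a triangulation $U$ of $\Sigma\setminus Q$, let $\bar X_U$ be $X_U$ with the punctures in $Q$ filled in. Simultaneous flips still move $\bar X_U$ a distance less than $1$. Subdividing triangles is also $3$-quasiconformal, so $\bar X_{S^*}$ and $\bar X_{T^*}$ are within distance $1$ of $X_S$ and $X_T$ respectively.

**Lemma 3.7.** *There is a universal $\varepsilon_1>0$ such that $\bar X_U$ is $\varepsilon_1$-thick whenever $U$ is obtained from $S^*$ by finitely many simultaneous flips of bases.*

*Proof.* First, no corner of $U$ at a point of $Q$ contains two prongs. This is true for $S^*$. It is preserved by flipping a base, because a base is not in $T^*$ and the two corners of its triangle adjacent to it contain no ends of arcs of $T^*$.

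Fix a closed geodesic of $\bar X_U$, and lift $U$ to its annular cover. We prove that any $t$ triangles there, with $b$ boundary sides in all, satisfy
$$t\le31b.\tag{3.3}$$
Glue these triangles along their common sides to form a compact planar surface $F$. It has $b$ boundary vertices, and its $k$ interior vertices are lifts of points of $Q$. Euler's formula gives $t=2k+b-2\chi(F)\le2k+3b$.

We now count apexes. Of the $3k$ prongs at interior vertices, say $f$ are arcs of $U$. The other $3k-f$ enter distinct apexes. The first $f$ end at boundary vertices. Two of them that are consecutive at a boundary vertex are separated there by an end of an arc of $T$. There are at least $f-b$ such gaps, and each contains either an apex or an end of an arc of $T$ that belongs to $U$. Arcs of the latter kind join boundary vertices of the planar surface $F$, and they are disjoint, non-trivial and pairwise non-homotopic. So there are at most $5b$ of them. Therefore
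$$t\ge(3k-f)+(f-b-10b)=3k-11b.$$
Combining the two estimates gives $k\le14b$, and (3.3) follows.

By the discrete Cheeger inequality, (3.3) gives a universal spectral gap for finitely supported functions on the dual graph. Apply this to the averages of a function over triangles, and use the Poincaré inequality on triangles and rhombi. We get
$$\int\phi^2\le C\int|\nabla\phi|^2$$
for compactly supported $\phi$, in the equilateral metric, with $C$ universal.

Write the annular cover conformally as $\mathbb R/\mathbb Z\times(0,m)$, with height function $y$. The geodesic then has length $\pi/m$. Take $\phi=\max\{0,\,m/4-|y-m/2|\}$, whose Dirichlet energy is $m/2$.

Every horizontal circle has equilateral length at least $1/10$. Indeed, a shorter non-trivial loop stays in the conical neighbourhood of one vertex, so it is peripheral. By the length–area inequality, the band $|y-m/2|\le m/8$ has area at least $m/400$. On this band $\phi\ge m/8$. Hence $m^3\le C'm$, and $m$ is universally bounded. ∎

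We take $\varepsilon_0$ to be a sufficiently small universal multiple of $\min\{1,\varepsilon_1\}$.

*Proof of Theorem 1.1.* Proposition 2.2 gives $D(S,T)\lesssim d(S,T)$. Proposition 3.5 with $R=\lceil M\rceil+1$, together with Lemmas 3.6 and 2.4, gives $d(S^*,T^*)\lesssim D(S,T)$.

For the reverse inequality, assume $S\ne T$, and let $U_0,\dots,U_n$ be the path from $S^*$ to $T^*$ given by Proposition 3.5. Lemma 2.4 and Proposition 2.2, applied to $\Sigma\setminus Q$, show that $n\lesssim D(S^*,T^*)\lesssim d(S^*,T^*)$. By Lemma 3.7,
$$S,\ X_S,\ \bar X_{U_0},\ \dots,\ \bar X_{U_n},\ X_T,\ T$$
is a sequence of neighbouring objects on $\Sigma$. Hence $W_M(S,T)\le2B(n+4)$. Since also $K(S,T)\le K(S^*,T^*)\le4^{d(S^*,T^*)}$, we conclude that $D(S,T)\lesssim d(S^*,T^*)$. ∎

## 4. The thick part of Teichmüller space

*Proof of Theorem 1.2.* Join consecutive surfaces in the sequence above by Teichmüller geodesics. These have length at most $1$ and $\min\{1,\varepsilon_1\}$-thick endpoints, so they are $\varepsilon_0$-thick. For every $R\ge100$ we obtain
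$$d_\varepsilon(X_S,X_T)\le C_R\big(\log(1+K(S,T))+\sigma_R(S,T)\big).\tag{4.1}$$
Lemma 2.4 then gives the first inequality.

Proposition 2.2 gives $W_M(S,T)\lesssim d_\varepsilon(X_S,X_T)+1$. It remains to show, when $\nu$ is finite, that
$$\log(1+K(S,T))\lesssim d_{\mathcal T}(X_S,X_T)+\log\nu.\tag{4.2}$$
Take an $L$-bi-Lipschitz map $X_S\to X_T$ with $\log L\lesssim1+d_{\mathcal T}(X_S,X_T)$. Truncate an arc of $S$ at the horocycles of length $1/(10L)$ around its cusps. The truncated arc has length at most $2\log(10L\nu)$.

Its image is at most $L$ times as long, and lies where the injectivity radius is at least $c/L^2$, for a universal $c$. There a unit ball meets $O(\nu L^2)$ lifts of arcs of $T$. The endpoints of the image lie on loops of length at most $1/10$ around cusps, so they can be joined to those cusps without crossing $T$. The arc therefore crosses $T$ at most polynomially many times in $L$ and $\nu$. By symmetry, (4.2) follows. ∎

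The term $\log\nu$ cannot simply be dropped. The Farey tessellation and its image under $z\mapsto mz$ define the same point of Teichmüller space, but have $K\ge m-1$.

*Proof of Theorem 1.3.* The lower bound is Proposition 2.2.

**Punctured surfaces.** Rafi and Tao [RT, Theorem A and the discussion after it] proved that, for $\varepsilon$ below the Margulis constant, the $\varepsilon$-thick part of moduli space has diameter $O(\log((g+p)/\varepsilon))$ in the induced path metric. Here $g$ is the genus and $p$ the number of punctures. Put $\lambda=\log(1+|\chi(\Sigma)|)$. There are thus triangulations $S,T$ with $d_\varepsilon(X,X_S)\lesssim\lambda$ and $d_\varepsilon(Y,X_T)\lesssim\lambda$.

Their degrees are at most $6|\chi(\Sigma)|$, so (4.2) gives $\log(1+K(S,T))\lesssim d_{\mathcal T}(X,Y)+\lambda$. The triangle inequality and Proposition 2.2 give
$$W_{3M}(S,T)\le3\big(W_M(S,X)+W_M(X,Y)+W_M(Y,T)\big)\lesssim W_M(X,Y)+\lambda.$$
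Now apply Theorem 1.2 with threshold $3M$.

**Closed surfaces.** In this part, *bounded* means bounded in terms of the genus and $\varepsilon$.

By Mumford compactness, $Y$ has two simple closed geodesics $\alpha,\beta$ crossing once, and a triangulation $T\supset\{\alpha,\beta\}$ whose only vertex is $\alpha\cap\beta$ and whose edges are geodesics of bounded length. The complement of $\alpha\cup\beta$ has convex boundary. So $T$ is also realized by geodesics in $X$, with its vertex $p$ at the crossing point of $\alpha$ and $\beta$. Let $S$ be a geodesic triangulation of $X$ with the single vertex $p$ and edges of bounded length. We regard $S$ and $T$ as triangulations of $\Sigma\setminus p$.

Take an $L$-bi-Lipschitz map $Y\to X$ with $\log L\lesssim1+d_{\mathcal T}(X,Y)$. Apply the Morse lemma to the lifts of $\alpha$ and $\beta$. It shows that the edges of $T$ have length in $X$ at most a bounded multiple of a fixed power of $L$. Hence $\log(1+K(S,T))$ is at most a universal multiple of $d_{\mathcal T}(X,Y)$ plus a bounded term.

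Now fill in $p$ along the path giving (4.1). This does not increase Teichmüller distances. It preserves thickness up to a universal factor, since any annulus contains a subannulus of half the modulus that misses $p$. We choose $\varepsilon_0$ to allow for this. By compactness, the ends of the resulting path are at bounded $d_\varepsilon$-distance from $X$ and $Y$. So it suffices to show that a tower with $R=\lceil2M\rceil$ has $\sum r_i\le2W_M(X,Y)$, up to a bounded additive error.

Let $c=\delta_{s+1}$, and let $g\in\pi_1(\Sigma)$ represent $\delta_i$. In the universal cover of $X$, a lift of $c$ is a geodesic segment. It crosses the geodesic edges $e,ge,\dots,g^{r_i}e$ at distinct points, so $g\ne1$. These edges have bounded length and are met in order by one geodesic. This forces them, and hence all the edges crossed by $\tilde\delta_i$, to lie at bounded distance from the axis of $g$.

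Write $\ell_i$ and $\ell_i'$ for the lengths of $\delta_i$ in $X$ and $Y$. There is then a bounded $E$ such that the following hold for $i<k\le s$.

- **(a)** A lift of the geodesic $\delta_k$ projects to a segment of length at least $r_i\ell_i-E$ in the axis of $g$.
- **(b)** $\ell_k\ge(r_i-1)\ell_i-E$, because a period of $\delta_k$ contains $r_i-1$ periods of $\delta_i$.
- **(c)** $h(\delta_i)\le E\ell_i$.
- **(d)** There are ideal points $\xi,\eta$ whose projections to the axis of $g$ are at least $r_i\ell_i-E$ apart in $X$, and at most $2\ell_i'+E$ apart in $Y$.

Statements (c) and (d) hold for $i=s$ as well. To see (d), assume $\delta_i\ne\alpha$, using $\beta$ otherwise. Extend the lift of $c$ at both ends by rays in lifts of $\alpha$, at angles at least $\pi/2$ in $X$. Let $\xi,\eta$ be the endpoints. When $c$ is long this path is a quasi-geodesic in $X$, which gives the first estimate. In $Y$ the arc $c$ has bounded length. By the collar lemma, a lift of $\alpha$ projects to a segment of length at most $\ell_i'$ plus a bounded term. This gives the second estimate.

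Call $i$ *good* if $r_i\min\{\ell_i,\ell_i'\}\ge100E$. By Lemma 2.4, $h(\delta_i)$ at least doubles with $i$. So (c) shows that $\ell_i\ge100E$ for all but boundedly many $i$. By (b) the remaining curves are distinct in $\Sigma$, so only boundedly many of them have $\ell_i'<100E$. There are thus boundedly many bad indices, and each has $r_i\le100E/\varepsilon$.

Let $i$ be good. By (a) and (b), every later $\delta_k$ differs from $\delta_i$ and follows it for more than a period. Being simple, it crosses $\delta_i$. By (d), the points $\xi$ and $\eta$ are separated by at least $0.99r_i$ periods in $X$ and at most $2+0.01r_i$ periods in $Y$. If they were on the same side of the axis, these two counts would differ by at most $2$. So the geodesic $\xi\eta$ crosses the axis, and $d_{\delta_i}(X,Y)\ge r_i/2\ge M$. Summing over good indices completes the proof. ∎

It remains to see that the punctures added in Theorem 1.1 are needed.

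**Proposition 4.1.** *There is $c>0$, depending only on $\varepsilon$ and $M$, such that for every $m\ge1$ the once-punctured surface of genus $4^m+1$ has triangulations $S\ne T$ with $d(S,T)\ge c\,m\,D(S,T)$.*

*Proof.* Let $\gamma$ bound an unpunctured subsurface of genus $4^m$. Every triangulation cuts this subsurface into discs, so it crosses $\gamma$ more than $4^m$ times. Suppose $d(U,U')\le m$. Then each arc of $U$ crosses $U'$ at most $4^m$ times. In the annular cover of $\gamma$, each of its lifts therefore misses some lift of an arc of $U'$ that crosses the core. Hence $d_\gamma(U,U')\le3$.

Let $T$ be the image of a fixed $S$ under the $k$-th power of the Dehn twist about $\gamma$. Then $d_\gamma(S,T)\ge k-2$, so $d(S,T)\ge m\big((k-2)/3-1\big)$.

On the other hand, the twist moves a thick surface on which $\gamma$ has length $1$ a universally bounded distance. By Proposition 2.2, $W_M(S,T)\lesssim k+C_S$, where $C_S$ does not depend on $k$. Also $\log(1+K(S,T))\le\log k+C_S$. Now take $k$ large. ∎

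This obstruction needs large genus. We do not know whether $d(S,T)\asymp D(S,T)$ holds on all planar surfaces. Nor do we know whether the additive terms in Theorem 1.3 can be replaced by a universal constant.
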